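\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{assump}{Assumption}
\renewcommand{\theassump}{A-\arabic{assump}}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathfrak{e}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\im}{Im}

\title[Optimal estimation from a large random matrix]{On the optimal estimation of quadratic forms and spectral functionals from a large random matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

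\begin{document}

\begin{abstract}
Let $X$ be an $N\times n$ complex Gaussian matrix, with $N/n\to c\in(0,1)$. One observes either $A+X/\sqrt n$ or $D^{1/2}X/\sqrt n$, where $A$ and $D$ are unknown and may have full rank. With $B=AA^*$ or $B=D$, we determine how well
$$
u^*f(B)u\qquad\text{and}\qquad \frac1N\tr f(B)
$$
can be estimated. For every continuous $f$, the minimax risk is governed by the approximation of $f$ by holomorphic functions on an explicit planar domain $\Omega$. For holomorphic $f$, the classical estimators based on the resolvent are asymptotically minimax, with the exact constant. The noise subspace projector of array processing can be estimated without any separation condition. Its optimal rate is $n^{-\gamma/2+o(1)}$, where $\gamma$ is the probability that a planar Brownian motion leaves $\Omega$ before it hits the signal spectrum. The optimal Wasserstein rate for the spectrum itself is $1/\log n$. All the lower bounds come from one finite-sample information inequality.
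\end{abstract}

\maketitle

\section{Introduction}

\subsection*{The model}
Let $X$ be an $N\times n$ matrix of noise. We observe one of the two matrices
\begin{equation}\label{eq:models}
\text{(I)}\quad \Sigma=A+\frac{X}{\sqrt n},\qquad\qquad
\text{(C)}\quad \Sigma=\frac{D^{1/2}X}{\sqrt n}.
\end{equation}
In the information-plus-noise model (I), the matrix $A$ is unknown and we set $B=AA^*$. In the covariance model (C), the positive definite matrix $D$ is unknown and we set $B=D$.

Hachem, Loubaton, Najim and Vallet \cite{HLNV} studied a model containing both. They proved that the bilinear forms of the resolvent $Q(z)=(\Sigma\Sigma^*-z)^{-1}$ lie within $O(n^{-1/2})$ of those of a deterministic matrix $T(z)$. Such approximations have since been pushed to local spectral scales \cite{KY,HHB,MM}. The statistical motivation of \cite{HLNV} is the inverse problem, which is to estimate
$$
\theta(f)=\tr Mf(B)
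$$
from $\Sigma$. We treat two choices of $M$, each with its own parametric rate $\eps_n$:
$$
\begin{array}{lll}
\text{quadratic forms:}& M=uu^*,\ u\text{ a known unit vector},&\eps_n=n^{-1/2};\\
\text{traces:}& M=N^{-1}I_N,&\eps_n=N^{-1}.
\end{array}
$$

When $N$ and $n$ are comparable, plug-in estimators are inconsistent. Following Girko \cite{Girko} and Mestre \cite{Mestre}, one corrects them by a contour integral of the resolvent, and obtains the so-called G-estimators. A leading example is the subspace estimator of \cite{VLM}, whose fluctuations are studied in \cite{VML}. It requires the noise eigenvalues of $\Sigma\Sigma^*$ to separate from the signal eigenvalues. Estimators of the whole spectrum, in these and related models, are given in \cite{EK,LW,KV,ATV,Maida}.

Three questions arise. Can a G-estimator be improved? What can be achieved when separation fails? What can be achieved when $f$ is not holomorphic? Optimality results exist for finite rank perturbations \cite{OMH}, and for smooth functionals in regimes where the noise is small \cite{KZ}. To our knowledge, none covers a general matrix $B$ in the proportional regime. There the eigenvectors form a nuisance parameter of dimension of order $n^2$, the Cram\'er--Rao bound is not sharp, and the likelihood of the eigenvalues is a spherical integral of full rank. This article answers the three questions without evaluating that integral.

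\subsection*{Assumptions, deterministic equivalents, G-estimators}
Let $x_1,\dots,x_N$ be the eigenvalues of $B$, let $u_i$ be the coordinates of $u$ in an eigenbasis, and put
$$
\nu_i=|u_i|^2,\qquad \mu_B=\frac1N\sum_i\delta_{x_i},\qquad \nu_B=\sum_i\nu_i\delta_{x_i}.
$$

\begin{assump}\label{ass:X}
The entries of $X$ are independent standard complex Gaussian variables, and $c_n=N/n\to c\in(0,1)$.
\end{assump}

\begin{assump}\label{ass:S}
The set $S\subset[0,\infty)$ is a finite union of compact intervals, some of which may be points. In model {\rm(C)}, $0\notin S$. A probability measure $\mu$ on $S$ is given.
\end{assump}

Let $\Theta_n(\tau)$ be the set of parameters $A$, or $D$, such that the spectrum of $B$ lies in $S$ and $W_1(\mu_B,\mu)\le\tau$. Here $W_1$ is the Wasserstein distance. The local minimax risk is
$$
r_n(f,\tau)=\inf_{\hat\theta}\ \sup_{\Theta_n(\tau)}\big(\E|\hat\theta-\theta(f)|^2\big)^{1/2},
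$$
where the infimum is over all measurable functions of $\Sigma$.

For $w\in\C$, set $s_k(w)=c\int x^k|x-w|^{-2}\mu(dx)$ and
\begin{equation}\label{eq:rho}
\text{(I)}\quad \varrho=s_1+\sqrt{s_0\,(|w|^2s_0+1-c)},\qquad\qquad \text{(C)}\quad \varrho=s_2,
\end{equation}
with $\varrho=\infty$ where $s_0=\infty$. The answers are expressed through the bounded sets
$$
\Omega=\{w:\varrho(w)>1\},\qquad \widehat\Omega=\{w:\varrho(w)\ge1\}.
$$
Domains of this kind describe the supports of free convolutions \cite{SC,Biane}.

\begin{assump}\label{ass:O}
$S\subset\Omega$.
\end{assump}

This rules out outliers. It holds, for instance, if $\mu$ charges the isolated points of $S$ and has a density bounded below on the rest of $S$. No regularity of the edges of the limiting spectrum is required.

The matrix $T(z)$ of \cite{HLNV} takes a simple form in our models. With $m(z)=n^{-1}\tr T(z)$, set
\begin{equation}\label{eq:bw}
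\begin{array}{lll}
\text{(I)}& b=(1+m)^{-1},& w=z(1+m)^2-(1-c_n)(1+m),\\
\text{(C)}& b=1-c_n-zm,& w=z/b.
\end{array}
\end{equation}
Then
\begin{equation}\label{eq:T}
b(z)\,T(z)=(B-w(z))^{-1}.
\end{equation}
Define $\hat b$ and $\hat w$ by \eqref{eq:bw} with $n^{-1}\tr Q$ in place of $m$. The G-estimator of $\theta(g)$ is
\begin{equation}\label{eq:G}
\hat\theta(g)=-\frac1{2\pi \mathbf i}\oint_\Gamma g(\hat w(z))\,\hat b(z)\,\tr MQ(z)\,\hat w'(z)\,dz .
\end{equation}
The contour $\Gamma$, and a convention on an event of exponentially small probability, are specified in Section \ref{sec:upper}.

\subsection*{Statement of the main results}
Open subsets of $\C$ are taken symmetric about the real axis. For an open set $O\supset S$, let $H(O)$ be the space of bounded holomorphic functions on $O$ that are real on $\R$. Write $\osc_Og=\sup_{w,w'\in O}|g(w)-g(w')|$. For a continuous $f:S\to\R$, put
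\begin{equation}\label{eq:modulus}
\ee(f,\eps;O)=\inf_{g\in H(O)}\Big\{\sup_S|f-g|+\eps\osc_Og\Big\}.
\end{equation}

\begin{theo}\label{th:rates}
Assume \ref{ass:X}, \ref{ass:S} and \ref{ass:O}, in model {\rm(I)} or {\rm(C)}. For traces, assume also that $S$ is an interval. Let $\Omega^-$ and $\Omega^+$ be bounded open sets such that
$$
S\subset\Omega^-,\qquad \overline{\Omega^-}\subset\Omega,\qquad \widehat\Omega\subset\Omega^+ .
$$
For every small enough $\tau>0$ there are $K$ and $n_0$ such that, for all $n\ge n_0$ and all continuous $f:S\to\R$,
\begin{equation}\label{eq:main}
K^{-1}\,\ee(f,\eps_n;\Omega^-)\ \le\ r_n(f,\tau)\ \le\ K\,\ee(f,\eps_n;\Omega^+).
\end{equation}
The upper bound is achieved by a G-estimator $\hat\theta(g)$, where $g$ is a near minimizer in \eqref{eq:modulus}.
\end{theo}

The sets $\Omega^\pm$ may be arbitrarily close to $\Omega$ and $\widehat\Omega$, and $f$ may depend on $n$. When $f$ is itself holomorphic, we obtain the exact constant.

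\begin{theo}\label{th:eff}
Assume \ref{ass:X}, \ref{ass:S} and \ref{ass:O}, in model {\rm(I)} or {\rm(C)}. Suppose that $S$ has no isolated point, and that $f\in H(O)$ for some open $O\supset\widehat\Omega$. For quadratic forms, fix a probability measure $\nu$ on $S$ and add the constraint $W_1(\nu_B,\nu)\le\tau$ to the definition of $\Theta_n(\tau)$. Then there is a finite number $V$ such that both
$$
\eps_n^{-2}\,r_n(f,\tau)^2\qquad\text{and}\qquad \eps_n^{-2}\sup_{\Theta_n(\tau)}\E|\hat\theta(f)-\theta(f)|^2
$$
have upper and lower limits, as $n\to\infty$, that tend to $V$ as $\tau\to0$. In particular, the G-estimator is locally asymptotically minimax among all estimators.
\end{theo}

\begin{rem}
In model (I), $\varrho(w(z))$ is the spectral radius of the stability matrix called $C_1$ in \cite[Section 6]{HLNV}, when $(\mu,c)$ is replaced by $(\mu_B,c_n)$. There it is used to control the direct problem. The theorems show that the region where it exceeds one describes what the noise erases.
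\end{rem}

\begin{rem}
We treat complex Gaussian noise only. The lower bound of Theorem \ref{th:rates} is not proved for traces when $S$ is disconnected, and Theorem \ref{th:eff} makes no claim when $S$ has isolated points.
\end{rem}

\subsection*{Contents}
Section \ref{sec:appli} gives two applications. Section \ref{sec:misc} states the two lemmas on which the lower bounds rest. Lemma \ref{lem:info} is an information inequality. It improves on Cram\'er--Rao by using higher derivatives, as Bhattacharyya \cite{Bha} did. The point is that invariance determines many higher derivatives in terms of the first one. Lemma \ref{lem:cont} deduces that the gradient of the mean of \emph{any} invariant statistic is, up to a negligible error, a holomorphic function on $\Omega$ evaluated at the $x_i$.

Sections \ref{sec:upper}, \ref{sec:lower} and \ref{sec:eff} prove the upper bound, the lower bound and the exact constant. Several ideas there are borrowed. The duality between bias--variance bounds and lower bounds goes back to \cite{DL}, and is combined with complex analysis in \cite{PW}. Integrating an information inequality along a curve is an argument of \cite{HL}. Invariance is used for lower bounds in principal component analysis in \cite{Wahl}.

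\section{Two applications to statistical signal processing}\label{sec:appli}

The proofs for this section are in Appendix \ref{app:appli}.

\subsection{Subspace estimation without separation}
Let $S=\{x_0\}\cup J$, where $J$ is a nondegenerate interval to the right of $x_0$, and let $f$ be the indicator of $x_0$. Then $\theta(f)=u^*\Pi u$, where $\Pi$ is the projector onto the noise subspace. In model (I) one takes $x_0=0$, so that $\Pi$ projects onto the kernel of $A^*$. These forms are the input of the MUSIC algorithm; see \cite[Section 2.2]{HLNV}. The rank of $A$ may be proportional to $n$.

Let $\gamma$ be the probability that a planar Brownian motion started at $x_0$ leaves $\Omega$ before it hits $J$. One always has $\gamma>0$.

\begin{coro}\label{cor:music}
Under \ref{ass:X}, \ref{ass:S} and \ref{ass:O}, the minimax risk for $u^*\Pi u$ satisfies
$$
\lim_{\tau\to0}\liminf_{n\to\infty}\frac{\log r_n(f,\tau)}{\log n}=
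\lim_{\tau\to0}\limsup_{n\to\infty}\frac{\log r_n(f,\tau)}{\log n}=-\frac\gamma2 .
$$
Moreover, $\gamma=1$ if and only if $\varrho\le1$ at some real point between $x_0$ and $J$.
\end{coro}

If $\varrho<1$ at such a point, then the limiting spectrum of $\Sigma\Sigma^*$ has a gap between noise and signal (Lemma \ref{lem:geom}). This is the separation condition of \cite{Mestre,VLM}. Apart from the borderline case, it is therefore necessary for the rate $n^{-1/2}$. It is not necessary for consistency, nor for a polynomial rate.

For example, take model (I) with $\mu=\delta_0$. Then $\Omega$ is the disc of radius $\sqrt c$, which is the classical threshold for a spike to create an outlier. If $J\subset(0,\sqrt c)$, all the signals are below that threshold, and $u^*\Pi u$ can still be estimated at a polynomial rate.

\subsection{Estimation of the spectrum}
Consistent estimators of $\mu_B$ have been known since \cite{EK}. The next result gives the optimal rate.

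\begin{coro}\label{cor:W}
Assume \ref{ass:X}, \ref{ass:S} and \ref{ass:O}, and let $S$ be a nondegenerate interval. For every small enough $\tau>0$ there is $K$ such that, for large $n$,
$$
\frac1{K\log n}\ \le\ \inf_{\hat\mu}\sup_{\Theta_n(\tau)}\big(\E\,W_1(\hat\mu,\mu_B)^2\big)^{1/2}\ \le\ \frac K{\log n}.
$$
\end{coro}

The information inequality is not asymptotic, and it also applies to small samples. Kong and Valiant \cite{KV} estimate the $k$th moment of a bounded covariance spectrum from $O_k(N^{1-2/k})$ samples, and deduce an estimator of the spectrum with error $O(1/k)$. This polynomial dependence is unavoidable.

\begin{prop}\label{prop:KV}
Consider model {\rm(C)} with standard complex Gaussian noise and arbitrary $N,n$. Let $k\ge2$ divide $N$, and suppose that $n+k\le N^{1-2/k}$. For every estimator $\hat\mu$, there is a matrix $D$ with spectrum in $[1,2]$ such that
$$
\PP\Big(W_1(\hat\mu,\mu_D)\ge \frac1{2k}\Big)\ge\frac14 .
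$$
\end{prop}

\section{Notations, preliminary results and outline of the proof}\label{sec:misc}

\subsection{Notations}
Constants $K$ may change from line to line. They depend on the fixed sets and measures, but not on $n$, $f$, the parameter or the statistic. We write ${:}\,P\,{:}$ for the Wick ordering of a polynomial $P$ in $X$ and $\bar X$.

\subsubsection*{Invariant statistics}
An \emph{invariant statistic} is a real function $\Phi$, bounded or polynomial, such that $\Phi(U\Sigma U')=\Phi(\Sigma)$ for all unitary $U,U'$ with $UM=MU$. The target and the class $\Theta_n(\tau)$ are invariant under this group. Clipping an estimator to the range of $\theta(f)$, and averaging it over the group, does not increase its maximal risk. So it suffices to prove lower bounds for bounded invariant statistics.

We work in bases where $B$ is diagonal and, in model (I), where $A=(\mathrm{diag}(\sqrt{x_i})\ \ 0)$. Suppose that the $x_i$ are distinct and positive. The mean $\E\Phi$ is real analytic in the parameter. For traces it is a function $\psi$ of $(x_i)$. For quadratic forms it is a function of $(x_i)$ and $(u_i)$, which does not depend on the phases of the $u_i$. It is then an analytic function $\psi$ of $(x_i)$ and $(\nu_i)$, including near $\nu_i=0$. We define the vector $\nabla\Phi\in\R^N$ by
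$$
(\nabla\Phi)_i=\frac{\partial\psi}{\partial x_i}\quad\text{(traces)},\qquad\quad
(\nabla\Phi)_i=\frac1{\sqrt n}\frac{\partial\psi}{\partial \nu_i}\quad\text{(quadratic forms)}.
$$
In the second case it is defined up to an additive constant. For a function $g$, we write $g^\sharp=g'$ for traces and $g^\sharp=g$ for quadratic forms. An unbiased estimator of $\theta(g)$ thus has $(\nabla\Phi)_i=\eps_ng^\sharp(x_i)$.

\subsubsection*{Words}
A \emph{letter} consists of a site $i$, a transition between two states, and a weight, which is a rational function of a variable $y$. In model (C) there is only one state, called $1$, and each site $i\le N$ carries one letter, of weight $x_i/(y-x_i)$. In model (I) there are two states, and each site $i\le N$ carries four letters:
\begin{equation}\label{eq:letters}
1\to1:\ \frac{\sqrt{x_i}}{y-x_i},\qquad 1\to2:\ \frac1{y-x_i},\qquad 2\to2:\ \frac{\sqrt{x_i}}{y-x_i},\qquad 2\to1:\ \frac y{y-x_i}.
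\end{equation}
In addition, each site $N<i\le n$ carries a \emph{null letter} $2\to1$ of weight $1$, and has $\nu_i=0$.

A \emph{word} $\alpha$ is a sequence of letters with distinct sites, each of which starts in the state where the previous one ends. Its length is $|\alpha|$, and $R_\alpha(y)$ is the product of its weights. Two kinds of words are singled out.
\begin{itemize}
\item A \emph{cycle} is a nonempty word which ends in its initial state.
\item A \emph{path} is a word of length at least $2$, whose first and last sites $i,i'$ satisfy $\nu_i\nu_{i'}>0$, and whose other sites $j$ satisfy $\nu_j=0$. In model (I) it must start in state $1$ and end in state $2$. We set $\nu_\alpha=\nu_i\nu_{i'}$ in model (I), and $\nu_\alpha=\nu_i\nu_{i'}/(x_ix_{i'})$ in model (C).
\end{itemize}
For $v\in\R^N$ and a rational function $R$, put $\langle v,R\rangle=\sum_{i\le N}v_i\Res_{x_i}R$. For instance, $\langle v,\prod_{i\in I}(y-x_i)^{-1}\rangle$ is the divided difference $v[I]$. With sums restricted to $|\alpha|\le n^{1/3}$, define
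\begin{equation}\label{eq:norm}
\|v\|_n^2=\sum_{\alpha\text{ cycle}}\frac{|\langle v,R_\alpha\rangle|^2}{|\alpha|\,n^{|\alpha|}}\ \ \text{(traces)},\qquad
\|v\|_n^2=\sum_{\alpha\text{ path}}\frac{\nu_\alpha|\langle v,R_\alpha\rangle|^2}{n^{|\alpha|-2}}\ \ \text{(forms)}.
\end{equation}
For a path, $R_\alpha(y)=O(y^{-2})$ at infinity. Hence the second seminorm vanishes on constants.

\subsection{Classical results}
We use two published facts.

\smallskip
(F1) \emph{For bounded parameters and bounded nonreal $z$, there are $K$ and $k$ such that}
$$
\big(\E|\tr M(Q(z)-T(z))|^2\big)^{1/2}\le K\eps_n|\im z|^{-k}.
$$
For quadratic forms this is \cite[Theorem 1.1]{HLNV}. For traces, the bias is bounded in \cite[Propositions 3.8(ii) and 3.9]{HLNV}, and the variance by the Gaussian Poincar\'e inequality.

\smallskip
(F2) \emph{Take a bounded sequence of parameters such that $\mu_B$ converges. Suppose that $m(z)$ extends holomorphically across a fixed open interval for all large $n$. Then, with probability tending to one, $\Sigma\Sigma^*$ has no eigenvalue in a given compact subinterval.} See \cite{BS} for model (C) and \cite{VLM} for model (I).

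\smallskip
We also need the inverse of $z\mapsto w(z)$. Set
$$
\begin{array}{lll}
\text{(I)}&\beta(w)=1-c\int(x-w)^{-1}\mu(dx),&\phi=w\beta^2+(1-c)\beta,\\[2pt]
\text{(C)}&\beta(w)=1-c\int x(x-w)^{-1}\mu(dx),&\phi=w\beta .
\end{array}
$$
A subscript $B$ means that $(\mu,c)$ is replaced by $(\mu_B,c_n)$. Taking the trace in \eqref{eq:T} gives $b(z)=\beta_B(w(z))$ and $z=\phi_B(w(z))$.

\begin{lemma}\label{lem:geom}
The sets $\{\varrho\le1\}$ and $\{\varrho<1\}$ are connected and unbounded. The function $\phi_B$ is one-to-one on $\{\varrho_B<1\}$. The functions $w(z)$, $b(z)$, $1/b(z)$ and $T(z)$ extend holomorphically to its image, where $w(z)$ is the inverse of $\phi_B$.
\end{lemma}

In particular, the components of $\Omega$ are simply connected.

\subsection{The two key estimates}

\begin{lemma}[Information inequality]\label{lem:info}
Suppose that the $x_i$ are distinct and positive. Then every invariant statistic satisfies
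$$
\|\nabla\Phi\|_n^2\ \le\ \exp(n^{-1/3})\,\var\Phi .
$$
\end{lemma}

Call $u$ \emph{sparse} if at most $\sqrt n$ of the $\nu_i$ are nonzero, and if these all lie in $[1/n,1/2]$.

\begin{lemma}[Analytic continuation]\label{lem:cont}
Let $\mathcal K\subset\Omega$ be compact. There are $\tau>0$ and $K$ such that the following holds for large $n$. Suppose that the $x_i$ are distinct positive points of $\mathcal K$, that $W_1(\mu_B,\mu)\le\tau$ and, for quadratic forms, that $u$ is sparse. If $\|v\|_n\le1$, then there are a function $G$, holomorphic near $\mathcal K$, and a constant $v_0$, equal to $0$ for traces, such that
$$
\sup_{\mathcal K}|G|\le K,\qquad \max_{i\le N}|v_i-v_0-G(x_i)|\le n^{-5}.
$$
\end{lemma}

The three lemmas are proved in Appendix \ref{app:misc}.

\subsection{Main steps of the proof}
In the next two propositions, $\Omega^\pm$ are as in Theorem \ref{th:rates}, $\tau$ is small and $n$ is large.

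\begin{prop}\label{prop:upper}
Assume \ref{ass:X}, \ref{ass:S} and \ref{ass:O}. For every $g\in H(\Omega^+)$,
$$
\sup_{\Theta_n(\tau)}\big(\E|\hat\theta(g)-\theta(g)|^2\big)^{1/2}\le K\eps_n\osc_{\Omega^+}g .
$$
\end{prop}

\begin{prop}\label{prop:lower}
In the setting of Theorem \ref{th:rates}, $\ee(f,\eps_n;\Omega^-)\le K\,r_n(f,\tau)$.
\end{prop}

Since $|\theta(f)-\theta(g)|\le\sup_S|f-g|$, these two propositions prove Theorem \ref{th:rates}.

For Theorem \ref{th:eff}, choose $\Omega^+\supset\widehat\Omega$ on which $f$ is a uniform limit of polynomials. This is possible by Runge's theorem, since the complement of $\widehat\Omega$ is connected. Let $\mathcal V$ be the set of pairs $(\mu',\nu')$ of probability measures on $S$ within distance $\tau$ of $(\mu,\nu)$. For traces, the second component is ignored. Call a pair \emph{regular} if both measures have densities on $S$ that are bounded above and below.

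\begin{prop}\label{prop:eff}
In the setting of Theorem \ref{th:eff}, and for small $\tau$, there is a continuous function $V_f$ on $\mathcal V$ with the following properties.
\begin{itemize}
\item[(i)] $\eps_n^{-2}\E|\hat\theta(f)-\theta(f)|^2-V_f(\mu_B,\nu_B)\to0$, uniformly on $\Theta_n(\tau)$.
\item[(ii)] If $(\mu',\nu')$ is regular and within distance less than $\tau'\le\tau$ of $(\mu,\nu)$, then $\liminf_n\eps_n^{-2}r_n(f,\tau')^2\ge V_f(\mu',\nu')$.
\end{itemize}
\end{prop}

Regular pairs are dense, because $S$ has no isolated point. Theorem \ref{th:eff} follows, with $V=V_f(\mu,\nu)$.

\section{Proof of Proposition \ref{prop:upper}}\label{sec:upper}

\subsection{The contour and the good event}
Let $\mathcal C$ be a finite union of positively oriented Jordan curves, with disjoint closed interiors, which enclose $\widehat\Omega$ and whose closed interiors lie in $\Omega^+$. Set $\Gamma=\phi(\mathcal C)$.

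On a neighbourhood of $\mathcal C$ and of its exterior, we have $\varrho<1$. These points are at a positive distance from $S$. So, for small $\tau$ and large $n$, we also have $\varrho_B<1$ there, and $\phi_B$ is uniformly close to $\phi$. We apply Lemma \ref{lem:geom} and the theorems of Hurwitz and Rouch\'e. They give a fixed closed neighbourhood $\mathcal U$ of the image under $\phi$ of $\mathcal C$ and its exterior, such that $w$, $b$, $1/b$ and $T$ are holomorphic near $\mathcal U$ for every parameter in $\Theta_n(\tau)$. On $\mathcal U$, the function $m$ is uniformly close to a function $m_\infty$ that depends only on $(\mu,c)$, and the curve $w(\Gamma)$ is close to $\mathcal C$.

Let $\mathcal G$ be the event that $\Sigma\Sigma^*$ has no eigenvalue in $\mathcal U$, and that $|n^{-1}\tr Q-m_\infty|\le\eta$ on $\mathcal U$. Choose $\eta$ so small that, on $\mathcal G$, the functions $\hat w$ and $\hat b$ are holomorphic in $\mathcal U$, and $\hat w$ maps a neighbourhood of $\Gamma$ close to $\mathcal C$. We define $\hat\theta(g)$ by \eqref{eq:G} on $\mathcal G$, and as $g(\min S)$ elsewhere. The estimator is linear in $g$, and a residue at infinity gives $\hat\theta(1)=1$.

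Take $\tau$ small compared with $\eta$. Apply (F1) and (F2) along subsequences. With probability tending to one, uniformly on $\Theta_n(\tau)$, both conditions of $\mathcal G$ then hold on a larger set than $\mathcal U$, and with $\eta/2$ in place of $\eta$. In that case they survive any perturbation of $\Sigma$ of small fixed norm. Gaussian concentration therefore gives $\PP(\mathcal G^c)\le Ke^{-n/K}$.

\subsection{The estimate}
The function $F(z)=\mathbf 1_{\mathcal G}\tr M(Q(z)-T(z))$ is holomorphic in $\mathcal U$ with values in $L^2$. By (F1), its norm is at most $K\eps_n|\im z|^{-k}$. On a circle with real centre $x$ and radius $r$, we have $|(z-x)^2-r^2|=2r|\im z|$. The maximum principle for $((z-x)^2-r^2)^kF(z)$ thus removes the factor $|\im z|^{-k}$. By Cauchy's formula, the supremum of $|F|$ near $\Gamma$ is $O(\eps_n)$ in $L^2$. The case $M=N^{-1}I_N$ shows that $\hat w-w$, $\hat w'-w'$ and $\hat b-b$ are $O(n^{-1})$ in the same sense.

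By \eqref{eq:T} and a change of variable,
$$
\theta(g)=-\frac1{2\pi\mathbf i}\oint_\Gamma g(w(z))\,b(z)\,\tr MT(z)\,w'(z)\,dz .
$$
After subtracting a constant, we may assume that $\sup|g|\le\osc_{\Omega^+}g$. Then $|g'|\le K\osc_{\Omega^+}g$ near $\mathcal C$. Subtracting the last display from \eqref{eq:G} gives the required bound on $\mathcal G$. The contribution of $\mathcal G^c$ is exponentially small. \qed

\section{Proof of Proposition \ref{prop:lower}}\label{sec:lower}

Write $\ee=\ee(f,\eps_n;\Omega^-)$, and assume that $\ee>0$. Let $\Phi$ be a bounded invariant estimator with maximal risk $r$. On $\Theta_n(\tau)$, its bias and its standard deviation are both at most $r$. We must show that $\ee\le Kr$.

Let $\mathcal K\subset\Omega$ be a finite union of disjoint closed Jordan domains whose interiors cover $\overline{\Omega^-}$. We shall apply Lemmas \ref{lem:info} and \ref{lem:cont} along curves in $\Theta_n(\tau/2)$, on which eigenvalues may coincide or vanish. To do so, one perturbs the curve so that the $x_i$ are distinct and positive except at finitely many times, integrates the resulting bound, and lets the perturbation tend to zero. This is legitimate because the mean and the variance of $\Phi$ are continuous in the parameter.

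\subsection{A least favourable direction}
The map $h\mapsto\ee(h,\eps_n;\Omega^-)$ is a seminorm on $C(S)$, dominated by the supremum norm. By the Hahn--Banach theorem, there is a signed measure $\pi$ on $S$ with
$$
\|\pi\|\le1,\qquad \int f\,d\pi=\ee,\qquad \Big|\int g\,d\pi\Big|\le\eps_n\osc_{\Omega^-}g\quad\text{for } g\in H(\Omega^-).
$$
In particular $\pi(S)=0$.

Let $k=\lceil\log^2n\rceil$. By Carath\'eodory's theorem, we may replace $\pi$ by a measure $\sum_{l=1}^{k+3}\pi_l\delta_{y_l}$ on $S$, of total variation at most one, with the same integrals of $f,1,x,\dots,x^k$. By the Bernstein--Walsh theorem, each $g\in H(\Omega^-)$ is within $Ke^{-k/K}\osc_{\Omega^-}g$ of a polynomial of degree $k$ on $S$. The new measure, still called $\pi$, therefore satisfies
\begin{equation}\label{eq:dual}
\Big|\int g\,d\pi\Big|\le2\eps_n\osc_{\Omega^-}g\qquad\text{for } g\in H(\Omega^-).
\end{equation}

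\subsection{Quadratic forms}
Take $x_l=y_l$ for $l\le k+3$, and let the other eigenvalues be quantiles of $\mu$. For $t\in[0,1]$, set
$$
\nu_l(t)=\frac{|\pi_l|+t\pi_l}4+\frac{1-\|\pi\|/4}{k+3}\qquad(l\le k+3),
$$
and $\nu_i(t)=0$ otherwise. These weights are realized by rotating the parameter. The vector $u$ is then sparse, since $|\pi_l|\le1/2$. By Lemmas \ref{lem:info} and \ref{lem:cont}, at each time we have $(\nabla\Phi)_i=v_0+G(x_i)+O(rn^{-5})$, with $\sup_{\mathcal K}|G|\le Kr$. Symmetrizing, we may assume that $G$ is real on $\R$. Then \eqref{eq:dual} gives
$$
\Big|\frac d{dt}\E\Phi\Big|=\frac{\sqrt n}4\Big|\sum_l\pi_l(\nabla\Phi)_l\Big|\le Kr .
$$
Between $t=0$ and $t=1$, the target increases by $\ee/4$. Hence $\ee/4\le2r+Kr$.

\subsection{Traces}
Here mass can only be moved by moving eigenvalues. We move them in a steady stream, so that the discreteness is invisible to smooth test functions.

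Fix $y_0\in S$, a small constant $\eta>0$, and a smooth $\zeta:\R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For each $l$, consider the eigenvalues
$$
x_{l,j}(t)=y_0+(y_l-y_0)\,\zeta\Big(\frac{j+\eta N\pi_lt}{\sqrt N}\Big).
$$
The index $j$ runs over the integers for which the argument of $\zeta$ lies in $[0,1]$ for some $t\in[0,1]$. These eigenvalues belong to the interval $S$, and there are at most $\eta N+o(N)$ of them in all. Let the others be fixed quantiles of $\mu$. For small $\eta$, the curve lies in $\Theta_n(\tau/2)$.

Let $F\in H(\Omega^-)$. The derivative of $\sum_jF(x_{l,j}(t))$ is $\eta N\pi_l$ times a Riemann sum, of mesh $N^{-1/2}$, for the derivative of $F(y_0+(y_l-y_0)\zeta)$. That derivative is smooth and compactly supported. By Poisson summation and $\pi(S)=0$,
\begin{equation}\label{eq:belt}
\frac d{dt}\sum_iF(x_i(t))=\eta N\int F\,d\pi+O(n^{-5}\osc_{\Omega^-}F).
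\end{equation}
At each time, let $F$ be a primitive of the function $G$ given by Lemmas \ref{lem:info} and \ref{lem:cont}, so that $\osc_{\Omega^-}F\le Kr$. All the velocities are $O(\sqrt N)$. By \eqref{eq:belt} and \eqref{eq:dual}, we get $|\frac d{dt}\E\Phi|\le Kr$.

It remains to compute the increment of the target. Choose $g\in H(\Omega^-)$ with $\sup_S|f-g|\le2\ee$ and $\osc_{\Omega^-}g\le2N\ee$. By \eqref{eq:belt}, $\theta(g)$ increases by $\eta\int g\,d\pi+o(\ee)$. At any time, only $o(N)$ of the $x_{l,j}$ are away from the points $y_0$ and $y_l$. Hence $\theta(f-g)$ increases by $\eta\int(f-g)\,d\pi+o(\ee)$. So $\theta(f)$ increases by $\eta\ee+o(\ee)$, and $\eta\ee/2\le2r+Kr$. \qed

\section{Proof of Proposition \ref{prop:eff}}\label{sec:eff}

\subsection{The limiting seminorm}
Let $(\mu',\nu')$ be regular. We use the following \emph{reference parameters}. The $x_i$ are distinct positive quantiles of $\mu'$. For quadratic forms, $\lfloor\sqrt n\rfloor$ of them are replaced by quantiles of $\nu'$, and these carry equal weights $\nu_i$. We perturb them slightly, if needed, to keep them distinct.

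For $g\in L^2(S)$, define $\|g\|\in[0,\infty]$ by passing formally to the limit in \eqref{eq:norm}. All lengths are allowed. Each normalized sum over a site $i\le N$ becomes an integral against $c\,\mu'$, and each null letter gives a factor $1-c$. The two ends of a path are integrated against $\nu'$. The integrands are defined at tuples of distinct points, and so almost everywhere.

Put $\mathcal B=\{g:\|g\|\le1\}$. This set is convex and symmetric, and it is closed in $L^2(S)$ by Fatou's lemma. The shortest words show that it is bounded in $L^2(S)$, modulo constants in the case of quadratic forms.

Consider parameters at distance $o(1)$ from the reference ones, in the sense of $\max_i|x_i-x_i^{\rm ref}|$ and of the relative error on the $\nu_i$. Let $v^{(n)}$ be vectors with $\|v^{(n)}\|_n\le1+o(1)$. By Lemma \ref{lem:cont} and Montel's theorem, along a subsequence there is a continuous $g$ such that
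\begin{equation}\label{eq:compact}
\max_i|v_i^{(n)}-v_0^{(n)}-g(x_i)|\to0 .
\end{equation}
By Fatou's lemma, $g\in\mathcal B$.

\subsection{The lower bound}
We show that, for every $f\in H(\Omega^+)$,
\begin{equation}\label{eq:LB}
\liminf_n\eps_n^{-1}r_n(f,\tau')\ge\|f^\sharp\| .
\end{equation}
Write $\lambda$ for $\mu'$ in the case of traces, and for $\nu'$ in the case of quadratic forms. Let $0<a<\|f^\sharp\|$, so that $f^\sharp/a\notin\mathcal B$. By the Hahn--Banach theorem, there is $h\in L^2(\lambda)$ with
$$
\int f^\sharp h\,d\lambda>a\qquad\text{and}\qquad\sup_{g\in\mathcal B}\Big|\int gh\,d\lambda\Big|\le1 .
$$
For quadratic forms, $\int h\,d\lambda=0$. Since $\mathcal B$ is bounded, we may take $h$ smooth and zero near the endpoints of $S$.

Fix $t_0>0$. For $t\in[0,t_0]$, move the reference parameter by
$$
x_i(t)=x_i+\frac tN h(x_i)\quad\text{(traces)},\qquad
\nu_i(t)=\nu_i\Big(1+\frac{t\,(h(x_i)-\bar h)}{\sqrt n}\Big)\quad\text{(forms)},
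$$
where $\bar h=\sum_i\nu_ih(x_i)=o(1)$. For large $n$, the curve lies in $\Theta_n(\tau')$. The target increases by at least $t_0a\eps_n$.

Let $\Phi$ be an invariant estimator with maximal risk $r$. The derivative $\frac d{dt}\E\Phi$ equals $N^{-1}\sum_i(\nabla\Phi)_ih(x_i)$ for traces, and $\sum_i\nu_i(\nabla\Phi)_i(h(x_i)-\bar h)$ for forms. By Lemma \ref{lem:info}, we may apply \eqref{eq:compact} to $\nabla\Phi/r$. It shows that this derivative is at most $(1+o(1))r$, uniformly in $t$. Therefore
$$
t_0a\eps_n\le2r+t_0(1+o(1))r .
$$
Letting $n\to\infty$, then $t_0\to\infty$, then $a\to\|f^\sharp\|$ proves \eqref{eq:LB}.

\subsection{Polynomials}
Let $p$ be a fixed polynomial, and move the contour in \eqref{eq:G} to infinity. On $\mathcal G$, the estimator $\hat\theta(p)$ then coincides with a polynomial $P$ in the moments $N^{-1}\tr(\Sigma\Sigma^*)^j$. For quadratic forms, $P$ also depends, affinely, on the $u^*(\Sigma\Sigma^*)^ju$.

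Expand $P$ in Wick-ordered terms, using the usual power counting for complex Gaussian matrices. A contraction inside one factor splits off a normalized trace. A contraction between two factors merges them, at a cost $O(n^{-2})$. After ordering, a normalized trace that still contains $X$ is $O(n^{-1})$ in $L^2$, a form $u^*\cdots u$ that still contains $X$ is $O(n^{-1/2})$, and these bounds multiply. The terms with no merging and no remaining $X$ add up to the value of $P$ at the deterministic equivalents, which is $\theta(p)$. This has two consequences.
\begin{itemize}
\item[(a)] $\E P-\theta(p)$ is $n^{-2}$ times a polynomial in the moments of $\mu_B$ and $\nu_B$, of bounded degree and with bounded coefficients.
\item[(b)] Up to $o(\eps_n)$ in $L^2$, $P-\theta(p)$ is a bounded linear combination of terms
$$
n^{-l/2}\,{:}\tr(MC_0X_1C_1\cdots X_lC_l){:}\,,\qquad l\ge1,\quad X_j\in\{X,X^*\},
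$$
where the $C_j$ are monomials in $A$ and $A^*$, or in $D^{1/2}$.
\end{itemize}
Computing the variance of these terms gives (i) for $p$, with $V_p$ a polynomial in the moments of $(\mu_B,\nu_B)$.

Now take the reference parameters, at which the $C_j$ are diagonal. Write each term in (b) as a sum over sites. In model (C), only row indices count as sites. The tuples with a repeated site contribute $o(\eps_n)$ in $L^2$. For quadratic forms, so do the tuples with an interior site $j$ such that $\nu_j>0$. What remains is a linear combination of the variables $\chi_\alpha$ of Appendix \ref{app:info}. For words of bounded length, the Gram matrix of these variables tends to the identity in operator norm. So the Bessel inequality that proves Lemma \ref{lem:info} is asymptotically an equality for $P$.

By (a), $\nabla P$ is the restriction to the $x_i$ of a polynomial $\eps_n(p^\sharp+o(1))$ of bounded degree. Its pairing with $R_\alpha$ vanishes for long words, and is a continuous function of the $x_i$ for short ones. We conclude that
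$$
V_p(\mu',\nu')=\|p^\sharp\|^2 .
$$

\subsection{End of the proof}
Let polynomials $p_j$ converge to $f$ uniformly on $\Omega^+$. By Proposition \ref{prop:upper} applied to differences, $V_{p_j}^{1/2}$ converges uniformly on $\mathcal V$. We call the limit $V_f^{1/2}$, and (i) holds. By \eqref{eq:LB} and Proposition \ref{prop:upper},
$$
\|f^\sharp-p_j^\sharp\|\le K\osc_{\Omega^+}(f-p_j)\to0 .
$$
Hence $V_f(\mu',\nu')=\|f^\sharp\|^2$ at regular pairs, and (ii) is \eqref{eq:LB}. \qed

\appendix

\section{Remaining proofs for Section \ref{sec:misc}}\label{app:misc}

\subsection{Proof of Lemma \ref{lem:geom}}
At fixed $|w|$, each $s_k$ is nonincreasing in $|\arg w|$, and hence so is $\varrho$. Moreover, $r\mapsto\varrho(-r)$ decreases on $(0,\infty)$. This is clear in model (C). In model (I) it follows from
$$
\varrho(-r)=c\int\frac{\mu(dx)}{x+r}+\frac{1-c}{r+\sqrt{r^2+(1-c)/s_0(-r)}}.
$$
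Any point can thus be joined to $-\infty$ without increasing $\varrho$. This proves the connectedness of the two sets. It also proves that of the upper half of $\{\varrho<1\}$, and it applies equally to $\varrho_B$.

In model (I), we have $\beta=1-s_1+\bar ws_0$. It follows that
$$
\frac{\im\phi(w)}{\im w}=(1-s_1)^2-s_0(|w|^2s_0+1-c).
$$
Where $\varrho<1$, this ratio is positive, and $\beta\ne0$ because $1-s_1>|w|s_0$. In model (C), the ratio equals $1-\varrho$, and $|1-\beta|\le\sqrt{c\varrho}<1$. At real points, the same expressions give $\phi'(w)$.

So $\phi_B$ maps the upper half of $\{\varrho_B<1\}$ into the upper half-plane. The identity $w(\phi_B(\omega))=\omega$ holds near infinity, and therefore on that connected set. Since $\phi_B'>0$ at real points, $w(z)$ extends across their images. The functions $b=\beta_B(w)$, $1/b$ and $T=b^{-1}(B-w)^{-1}$ extend with it. \qed

\subsection{Proof of Lemma \ref{lem:info}}\label{app:info}
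To each cycle or path $\alpha$ we attach a mixed derivative $\partial^\alpha$ with respect to the parameter, with one factor for each edge. The edges join consecutive sites. For a cycle, one more edge joins the last site to the first. We write $k$ for the number of edges, and $E$ for a perturbation of the parameter.

In model (C), the edge $i\to i'$ corresponds to the variable $E_{ii'}$. In model (I), it corresponds to $E_{ii'}$ if the state between the two letters is $2$, and to $\overline{E_{i'i}}$ if that state is $1$. Derivatives are taken in the sense of Wirtinger. Distinct words give distinct sets of variables, except that the $|\alpha|$ rotations of a cycle give the same set.

\subsubsection*{Step 1: invariance determines $\partial^\alpha\E\Phi$}
To compute $\partial^\alpha$, set all other variables to zero, and work modulo the squares of the variables of $\alpha$. Let $\epsilon_\alpha$ be the product of these variables.

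In model (I), $(y-AA^*)^{-1}$ is the upper left block of the inverse of
$$
\begin{pmatrix}y&-A\\-A^*&1\end{pmatrix},
$$
and the determinant of this matrix is $\det(y-AA^*)$. At diagonal $A$, the inverse splits into blocks
$$
\frac1{y-x_i}\begin{pmatrix}1&\sqrt{x_i}\\ \sqrt{x_i}&y\end{pmatrix}\quad(i\le N),\qquad\qquad 1\quad(N<i\le n).
$$
Their entries are the weights \eqref{eq:letters}. State $1$ means that a site is entered through its row, and state $2$ that it is entered through its column. The Neumann series in $E$ is a sum over walks along the edges of $\alpha$, and no edge can be used twice.

Let $\alpha$ be a cycle. The only nonempty closed walk is then $\alpha$, so $-\log\det(y-B)$ changes by $R_\alpha(y)\epsilon_\alpha$. Comparing the poles shows that $x_i$ changes by $(\Res_{x_i}R_\alpha)\epsilon_\alpha$. Since $\epsilon_\alpha^2=0$, the chain rule gives
\begin{equation}\label{eq:cyc}
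\partial^\alpha\E\Phi=\langle\nabla\Phi,R_\alpha\rangle\qquad\text{(traces)}.
\end{equation}

Let $\alpha$ be a path from $i$ to $i'$. There is no nonempty closed walk, so the eigenvalues do not change. The only nonempty walk between two sites where $u$ is nonzero is $\alpha$. So $u^*(y-B)^{-1}u$ changes by $\bar u_iu_{i'}R_\alpha(y)\epsilon_\alpha$, and $\nu_j$ changes by the residue of this function at $x_j$. Hence
\begin{equation}\label{eq:path}
\partial^\alpha\E\Phi=\sqrt n\,\bar u_iu_{i'}\langle\nabla\Phi,R_\alpha\rangle\qquad\text{(forms)}.
\end{equation}

In model (C), the same argument applies to $(y-D-E)^{-1}$. It gives \eqref{eq:cyc} and \eqref{eq:path} with $\prod_{j\in\alpha}(y-x_j)^{-1}$ in place of $R_\alpha$.

\subsubsection*{Step 2: Bessel's inequality}
In model (I), let $\chi_\alpha$ be the Wick ordering of $\epsilon_\alpha$, evaluated at $E=X$. Take one representative for each cycle up to rotation. The $\chi_\alpha$ are centered and orthonormal, and Gaussian integration by parts gives $\partial^\alpha\E\Phi=n^{k/2}\E[\Phi\bar\chi_\alpha]$. Thus
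$$
\sum_\alpha n^{-k}|\partial^\alpha\E\Phi|^2\le\var\Phi .
$$
With \eqref{eq:cyc} or \eqref{eq:path}, this is the lemma.

In model (C), the heat equation shows that $\partial/\partial D_{ii'}$ acts on the mean as
$$
(x_ix_{i'})^{-1/2}\sum_j\frac{\partial^2}{\partial X_{ij}\,\partial\bar X_{i'j}} .
$$
With products taken over the edges $i\to i'$ of $\alpha$, we get
$$
\prod\sqrt{x_ix_{i'}}\ \partial^\alpha\E\Phi=n^{k/2}\E[\Phi\bar\chi_\alpha],\qquad
\chi_\alpha=n^{-k/2}\,{:}\prod(XX^*)_{ii'}{:}\,.
$$
The factors $\sqrt{x_ix_{i'}}$ produce the numerators of $R_\alpha$ and the denominator of $\nu_\alpha$.

Regard $\alpha$ as a bijection from the tails of its edges to their heads. By Wick's formula, $\E\chi_\alpha\bar\chi_{\alpha'}=0$ unless $\alpha$ and $\alpha'$ have the same tails and the same heads. In that case it equals $n^{\#-k}$, where $\#$ is the number of cycles of the permutation $\alpha^{-1}\alpha'$. The row sums of the Gram matrix are therefore at most $\prod_{l<k}(1+l/n)\le e^{k^2/n}$. Bessel's inequality holds with this factor, and $k\le n^{1/3}$. \qed

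\smallskip
For later use, we record what this argument gives for cycles of a single length $k$ in model (C). For all $N$ and $n$,
\begin{equation}\label{eq:single}
(k-1)!\sum_{|I|=k}\ \prod_{i\in I}x_i^2\ (\nabla\Phi)[I]^2\ \le\ n(n+1)\cdots(n+k-1)\,\var\Phi .
\end{equation}

\subsection{Proof of Lemma \ref{lem:cont}}
For traces, call every site \emph{free}. For quadratic forms, call a site free if $\nu_i=0$. Let $\mathcal W_k$ be the set of words of length $k$, on free sites, that start in state $1$.

\subsubsection*{Step 1: reduction to two bounds}
We construct a vector $\tilde v$ for which the numbers
$$
d(\alpha,i)=\big\langle\tilde v,R_\alpha/(y-x_i)\big\rangle\qquad(i\le N,\ i\notin\alpha)
$$
satisfy, for $k\le n^{1/4}$,
\begin{equation}\label{eq:H}
\sum_{\alpha\in\mathcal W_k}\sum_{i\text{ free}}d(\alpha,i)^2\le K(k+1)n^{k+1},\qquad
\max_i\sum_{\alpha\in\mathcal W_k}d(\alpha,i)^2\le K(k+1)n^{k+1}.
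\end{equation}

We use the following way of \emph{appending} a site $i$ to a word. In model (I), we add a null letter if the word ends in state $2$, and then the letter $1\to2$ at $i$. This multiplies the weight by $1/(y-x_i)$. Since $c<1$, there are at least $n/K$ choices for each null letter, which makes up for the extra factor $1/n$ in \eqref{eq:norm}. In model (C), we simply add the letter at $i$. This multiplies the weight by $x_i/(y-x_i)$, and $x_i$ is bounded below because $0\notin\Omega$.

For traces, take $\tilde v=v$. Append $i$ to $\alpha$ and, in model (I), add a final null letter. The result is a cycle, so $\|v\|_n\le1$ gives \eqref{eq:H}.

For quadratic forms, let $i_0\ne i$ be two sites that are not free. Form a path as follows: start with $i_0$, return to state $1$ by a null letter in model (I), continue with $\alpha$, and append $i$. The hypothesis $\|v\|_n\le1$ gives $\sum_{i_0\ne i}\nu_{i_0}\nu_i\Delta_{i_0i}\le K$, where
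$$
\Delta_{i_0i}=\sum_{k\le2n^{1/4}}n^{-k}\sum_{\alpha\in\mathcal W_k}\Big\langle v,\frac{R_\alpha}{(y-x_{i_0})(y-x_i)}\Big\rangle^2 .
$$
Fix $i_0$ such that $\sum_{i\neq i_0}\nu_i\Delta_{i_0i}\le K$, and put $\tilde v_j=(v_j-v_{i_0})/(x_j-x_{i_0})$ for $j\ne i_0$. From now on, the site $i_0$ is left out. The pairings in $\Delta_{i_0i}$ are then the $d(\alpha,i)$. Since $\nu_i\ge1/n$, the second bound in \eqref{eq:H} holds for the sites that are not free.

Since $\nu_{i_0}\le1/2$, there is a site $i_1$ with $\Delta_{i_0i_1}\le2K$. For a free site $j$, write
$$
\frac1{y-x_j}=\frac1{y-x_{i_1}}+\frac{x_j-x_{i_1}}{(y-x_j)(y-x_{i_1})}.
$$
This expresses $d(\alpha,j)$ through $d(\alpha,i_1)$ and $d(\alpha',i_1)$, where $\alpha'$ is $\alpha$ with $j$ appended. The first bound in \eqref{eq:H} follows, and it implies the second one for free sites.

It now suffices to approximate $\tilde v$ by a holomorphic function $\tilde G$. For traces we then take $G=\tilde G$. For forms we take $G(w)=(w-x_{i_0})\tilde G(w)$ and $v_0=v_{i_0}$.

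\subsubsection*{Step 2: interpolants}
For a word $\alpha$, define
$$
P_\alpha(w)=R_\alpha(w)^{-1}\sum_j\frac{\tilde v_j\Res_{x_j}R_\alpha}{w-x_j},\qquad P_\emptyset=0 .
$$
This function is holomorphic, except at $w=0$ when $\alpha$ contains a letter of weight $y/(y-x_j)$. It does not depend on the order of the letters. We have $P_\alpha(x_i)=\tilde v_i$ if $i\in\alpha$, and otherwise
\begin{equation}\label{eq:rem}
\tilde v_i-P_\alpha(x_i)=d(\alpha,i)/R_\alpha(x_i).
\end{equation}
Adding a null letter does not change $P_\alpha$. If $\ell$ is any other letter, at site $i$, then
\begin{equation}\label{eq:inc}
P_{\alpha\ell}(w)-P_\alpha(w)=\kappa_\ell(w)\,d(\alpha,i)/R_\alpha(w).
\end{equation}
Here $\kappa_\ell=x_i/w$ for the letter of weight $y/(y-x_i)$, and $\kappa_\ell=1$ otherwise. Indeed,
$$
\frac{R_\ell(y)/R_\ell(w)-1}{w-y}=\frac{\kappa_\ell(w)}{y-x_i}.
$$

\subsubsection*{Step 3: random words adapted to a point}
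Let $w_0\in\Omega$. For each letter $\ell$ at a free site, let $q_\ell$ be $|R_\ell(w_0)|^2$, with the denominator $|w_0-x_i|^2$ replaced by $|w_0-x_i|^2+\eta$. Consider the matrix, indexed by the states, whose entry $(a,a')$ is $n^{-1}\sum_{\ell:\,a\to a'}q_\ell$. Let $n\to\infty$, $\tau\to0$ and then $\eta\to0$. The matrix tends to
$$
\begin{pmatrix}s_1&s_0\\|w_0|^2s_0+1-c&s_1\end{pmatrix}\quad\text{in model (I)},\qquad\qquad s_2\quad\text{in model (C)},
$$
if $s_0(w_0)<\infty$. In every case, its Perron root $\varrho_1$ tends to $\varrho(w_0)>1$. We fix $\eta$ and $\tau$ so that $\varrho_1$ stays bounded away from $1$. The entries of its Perron vector $p$ are comparable.

Run the Markov chain that starts in state $1$ and, from state $a$, chooses the letter $\ell:a\to a'$ with probability $q_\ell p_{a'}/(n\varrho_1p_a)$. Each letter has probability at most $K/n$. On a small enough disc $U$ centered at $w_0$, we have $q_\ell/\varrho_1\le|R_\ell(w)|^2/\varrho_*$ for a fixed $\varrho_*>1$ and all $\ell$. Therefore
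\begin{equation}\label{eq:prob}
\PP(\text{the first $k$ letters form }\alpha)\le K(n\varrho_*)^{-k}|R_\alpha(w)|^2\qquad(w\in U).
\end{equation}
If $w_0\ne0$, we choose $U$ at a positive distance from $0$. If $w_0=0$, the letters of weight $y/(y-x_i)$ have probability zero. In both cases $\kappa_\ell$ is bounded on $U$.

Cover a compact neighbourhood of $\mathcal K$ in $\Omega$ by finitely many such discs $U_j$. Run the corresponding chains independently, for $L=2\lceil\log^2n\rceil$ steps each, and call the results $\alpha_j$. Condition on the event that every chain ends in state $1$ and that all the sites are distinct. Since $L$ is even, and a repetition has probability $O(L^2/n)$, this event has probability at least $1/K$. After conditioning, \eqref{eq:prob} still holds for $\alpha_j$ on $U_j$, and for the concatenation $\alpha_j\alpha_{j'}$ on $U_j\cap U_{j'}$. It also holds, with an extra factor $K/n$, when the site of the next letter is prescribed.

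By \eqref{eq:prob} and \eqref{eq:H}, the increment \eqref{eq:inc} at step $k$ has second moment at most $K(k+1)\varrho_*^{-k}$. Put $G_j=\E P_{\alpha_j}$, which is holomorphic on $U_j$. Summing the increments gives $|G_j|\le K$ on $U_j$.

On $U_j\cap U_{j'}$, the same bound for the steps $k\ge L$ shows that $G_j$ is within $n^{-7}$ of $\E P_{\alpha_j\alpha_{j'}}$. The latter is symmetric in $j$ and $j'$. Hence $|G_j-G_{j'}|\le2n^{-7}$. Finally, \eqref{eq:rem}, \eqref{eq:prob} and the second bound in \eqref{eq:H} give $|\tilde v_i-G_j(x_i)|\le n^{-7}$ whenever $x_i\in U_j$.

\subsubsection*{Step 4: gluing}
Let $(\xi_j)$ be a smooth partition of unity subordinate to the discs, on a neighbourhood of $\mathcal K$. The function $\sum_j\xi_jG_j$ is bounded there, and is within $n^{-7}$ of $\tilde v_i$ at $x_i$. Since $\sum_j\bar\partial\xi_j=0$, its $\bar\partial$ derivative is $O(n^{-7})$. Subtracting the Cauchy transform of this derivative over the neighbourhood gives a holomorphic function $\tilde G$, at a further cost $O(n^{-7})$. \qed

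\section{Remaining proofs for Section \ref{sec:appli}}\label{app:appli}

\subsection{Proof of Corollary \ref{cor:music}}
For an open set $O\supset S$, let $\gamma(O)$ be the probability that the Brownian motion leaves $O$ before it hits $J$.

Let $g\in H(O)$, and put $a=\sup_S|f-g|+\eps\osc_Og$, with $\eps\le1$. Then $|g|\le a$ on $J$, and $|g|\le2a/\eps$ on $O$. The two-constants theorem gives
$$
1-a\le|g(x_0)|\le a^{1-\gamma(O)}(2a/\eps)^{\gamma(O)}.
$$
Hence $\ee(f,\eps;O)\ge\eps^{\gamma(O)}/3$.

Conversely, suppose that the component $O_0$ of $x_0$ is simply connected. If it does not contain $J$, then $\gamma(O)=1$, and $g=\mathbf 1_{O_0}$ gives $\ee\le\eps$. Otherwise, the probability of hitting $J$ before leaving $O_0$ is the Green potential of a measure $\sigma$ on $J$, and it equals $1$ on $J$ \cite{ST}. Take Blaschke products $g_k$ of $O_0$, real on $\R$, with $k$ zeros in $J$ whose empirical measure tends to $\sigma/\|\sigma\|$. Put $t=k/\|\sigma\|$. Then
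$$
|g_k(x_0)|=e^{-t(1-\gamma(O))+o(t)},\qquad\quad \sup_J|g_k|\le e^{-t+o(t)},
$$
where the second bound follows from the lower semicontinuity of the Green kernel. Take $g=g_k/g_k(x_0)$ on $O_0$ and $g=0$ elsewhere, with $e^{-t}$ of order $\eps$. This gives $\ee(f,\eps;O)\le\eps^{\gamma(O)-o(1)}$.

In view of Theorem \ref{th:rates}, it remains to show that $\gamma(\Omega^\pm)\to\gamma$ as $\Omega^-\uparrow\Omega$ and $\Omega^+\downarrow\widehat\Omega$. The sets $\Omega^+$ can be chosen with simply connected components, by Lemma \ref{lem:geom}. The limit for $\Omega^-$ follows from the continuity of the paths. For $\Omega^+$, we need the Brownian motion to leave $\widehat\Omega$ immediately after it leaves $\Omega$.

The equation $\varrho=1$ has finitely many real solutions, since they are zeros of $\phi'$ away from $S$. These points are almost surely not visited. At a nonreal boundary point, the derivative of $\varrho$ in $\arg w$ is nonzero, unless $\mu=\delta_0$, in which case $\Omega$ is a disc. So the boundary is almost surely smooth at the exit point, and has $\{\varrho<1\}$ on one side. The claim follows.

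Finally, suppose that $\varrho(r)\le1$ for some $r$ between $x_0$ and $J$. Then $\varrho\le1$ on the whole circle $|w|=r$, so $\gamma=1$. If there is no such $r$, then $\Omega$ contains a segment joining $x_0$ to $J$, so $\gamma<1$. \qed

\subsection{Proof of Corollary \ref{cor:W}}
Let $f$ be a $1$-Lipschitz sawtooth on $S$ that takes the values $\pm1/(Kk)$ alternately at $k+2$ points. Its distance to the polynomials of degree $k$ is $1/(Kk)$. Any $g\in H(\Omega^-)$ with $\osc g\le N$ is within $KNe^{-k/K}$ of such a polynomial. Taking $k$ to be a large multiple of $\log n$, we get $\ee(f,N^{-1};\Omega^-)\ge1/(K\log n)$. Since $|\int f\,d\hat\mu-\theta(f)|\le W_1(\hat\mu,\mu_B)$, Theorem \ref{th:rates} gives the lower bound.

For the upper bound, Proposition \ref{prop:upper} provides estimates of the first $k$ moments of $\mu_B$ with total error $K^k/n$ in $L^2$. Let $\hat\mu$ be a probability measure on $S$ that fits them best. By Jackson's theorem, each $1$-Lipschitz function vanishing at a point of $S$ is within $K/k$ of a polynomial of degree $k$ with coefficients at most $K^k$. The risk is therefore at most $K/k+K^k/n$. Take $k$ to be a small multiple of $\log n$. \qed

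\subsection{Proof of Proposition \ref{prop:KV}}
As in \cite{KV}, we use Chebyshev polynomials to build spectra with matching moments. Let $p(x)=\cos(k\arccos(2x-3))$, whose leading coefficient is $2^{2k-1}$. For $t\in[-1,1]$, let $D_t$ have as eigenvalues the $k$ roots of $p=t$, each repeated $N/k$ times. The roots keep their order, move monotonically, and sweep out $[1,2]$ once. So $W_1(\mu_{D_{-1}},\mu_{D_1})=1/k$.

Let $0\le\Phi\le1$ be invariant. Each root moves with velocity $1/p'(x)$. Consequently,
$$
\frac d{dt}\E\Phi=\frac Nk\,2^{1-2k}\,\operatorname{avg}_I\,(\nabla\Phi)[I],
$$
where $I$ ranges over the $(N/k)^k$ sets that contain one copy of each root. We now use \eqref{eq:single}, which extends by continuity to repeated eigenvalues for these sets $I$. We also use $\var\Phi\le1/4$ and $k^k/k!\le e^k$. The average is then at most $\frac12\sqrt k\,(e(n+k)/N)^{k/2}$ in absolute value. Therefore
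$$
|\E_{D_1}\Phi-\E_{D_{-1}}\Phi|\le\frac{2N}{\sqrt k}\Big(\frac{e(n+k)}{16N}\Big)^{k/2}\le\frac2{\sqrt k}\Big(\frac e{16}\Big)^{k/2}<\frac12 .
$$
If the proposition failed, the group average of the indicator of $\{W_1(\hat\mu,\mu_{D_1})<1/(2k)\}$ would have mean above $3/4$ at $D_1$ and below $1/4$ at $D_{-1}$. This is a contradiction. \qed

\end{document}
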